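\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Lip}{Lip}

\title{Optimal Lipschitz Bounds for Generators of Homotopy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Serre's theorem, the homotopy groups of a simply connected finite complex $Y$ are finitely generated. An argument of Gromov suggests that the Lipschitz constants of generators are bounded by a tower of exponentials.

We determine the optimal form of such a bound. The group $\pi_m(Y)$ is generated by maps of Lipschitz constant at most $\exp(C^m)$, where $C$ depends only on $Y$, and every torsion class has such a representative. Conversely, we construct a complex with twenty cells, and a closed manifold, for which every generating set of $\pi_m$ needs Lipschitz constant $\exp(2^{m/3})$ when $m$ is large and even.
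\end{abstract}

\section{Introduction}

This article determines how large the Lipschitz constants of generators of homotopy groups may have to be as the dimension grows.

Throughout, $Y$ is a simply connected finite simplicial complex with a piecewise Riemannian metric. Closed simply connected Riemannian manifolds are examples. For $\alpha\in\pi_m(Y)$, let $\Lip(\alpha)$ be the infimal Lipschitz constant of a representative defined on the unit sphere $S^m$. Serre's finiteness theorem \cite{Serre} implies that the following numbers are finite:
\begin{align*}
G_Y(m)&=\inf\{L\ge0:\text{ the classes with }\Lip(\alpha)\le L\text{ generate }\pi_m(Y)\},\\
L_Y(m)&=\max\{\Lip(\alpha):\alpha\in\pi_m(Y)\text{ has finite order}\}.
\end{align*}
Up to factors bounded independently of $m$, they depend only on the homotopy type of $Y$. H.~Y.~Cheng \cite{Cheng} asked how fast $L(m,n)=L_{S^n}(m)$ grows, and proposed improving on the tower of exponentials suggested by an argument of M.~Gromov. We study this effective form of Serre's theorem for an arbitrary $Y$.

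\subsection{Serre finiteness and the main theorems}

\begin{theorem}\label{thm:upper}
There is a constant $C=C(Y)$ such that, for all $m\ge2$,
\[
G_Y(m)\le\exp(C^m)\qquad\text{and}\qquad L_Y(m)\le\exp(C^m).
\]
The order of the torsion subgroup of $\pi_m(Y)$ is also at most $\exp(C^m)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a CW complex with one vertex, seven $3$-cells and twelve $6$-cells such that every $Y$ of its homotopy type satisfies
\[
G_Y(m)\ge\exp(2^{m/3})\qquad\text{for all sufficiently large even }m.
\]
The same inequality holds for some closed simply connected Riemannian manifold.
\end{theorem}

Thus $\log\log G_Y(m)$ grows at most linearly, and linear growth occurs.

The classes responsible for Theorem~\ref{thm:lower} have infinite order. We do not claim that Theorem~\ref{thm:upper} is optimal for torsion classes, and we do not determine the growth of $L(m,n)$. In the other direction, classical Morse theory gives the following.

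\begin{proposition}\label{prop:sphere}
For every odd prime $p$, $L(2p,3)\ge p-1$.
\end{proposition}

\subsection{Main technical challenges}

Serre's proof kills homotopy groups one at a time, and each step involves linear algebra over $\ZZ$. A system of size $N$ may have only solutions of size $e^N$, and these determine the size of the next system. This is where a tower comes from. Even if every system is reduced to size $C^m$, applying Cramer's rule $m$ times gives only $\exp(C^{m^2})$.

For the optimal bound we must therefore nest only a bounded number of applications of Cramer's rule, each to a matrix of singly exponential size. Our spaces, however, have doubly exponentially many simplices. In addition, the free part of the homotopy groups calls for the infinite complexes $K(\ZZ,n)$. These must be replaced by finite complexes without creating extra homology.

\subsection{Proving Theorem \ref{thm:upper} using the loop space}

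We begin with a small model $Z$ of the universal cover of $\Omega Y$. A loop space is rationally a product of Eilenberg--MacLane spaces, so one map $Z\to W$ to such a product captures all of its rational homotopy. The fiber has finite homotopy groups, whose orders we bound. We then build a complex $X\simeq Z$ in which generators are represented by single simplices.

Averaging over finite groups gives a rational chain contraction of the pair $(X,Z)$, and rounding makes it integral. An extension argument in a free simplicial group turns the contraction into short words for the generators. Finally, short words give Lipschitz maps.

\subsection{Proving Theorem \ref{thm:lower} using a machine with two stacks}

The loop space homology of a product of two wedges of spheres has a basis consisting of pairs of words. We regard these words as two stacks, and attach cells along Whitehead products that encode the moves of a machine. The machine traverses a binary tree of depth $k$ and doubles a coefficient $2^k-1$ times. Its entire run is a homotopy class in dimension $2k+8$. The final coefficient is an integral over the sphere, so it forces a large Lipschitz constant.

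\subsection{Earlier quantitative finiteness results}

The subject was initiated by Gromov \cite{Gromov78,Gromov99}. The closest earlier work is that of M.~Filakovsk\'y, P.~Franek, U.~Wagner and S.~Zhechev \cite{FFWZ}, which builds on C.~Berger's effective Hurewicz theorem \cite{Berger}. For fixed $m$ and a $1$-reduced simplicial set of size $N$, they construct generators of $\pi_m$ of size $2^{P_m(N)}$, where $P_m$ is a polynomial depending on $m$. They also show that exponential dependence on $N$ is necessary. We fix the space and let $m$ vary. A.~Nabutovsky and R.~Rotman proved a quantitative Hurewicz theorem for Riemannian manifolds \cite{NR}.

Several of our methods have precedents. Our use of reductions of chain complexes follows effective homology \cite{RS}. Rounding a rational solution and treating finite homotopy groups separately are central ideas of \cite{CDMW,Manin}, where the dimension is fixed. Bounds on the $p$-ranks and $p$-exponents of homotopy groups appear in \cite{Henn,Burklund}; we need cruder bounds that hold for all primes at once. The idea of encoding computations in loop space homology is due to D.~Anick \cite{Anick}.

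\subsection{Organization of content}

Section~\ref{sec:def} fixes our measures of size. Section~\ref{sec:words} converts chain contractions into Lipschitz maps. Section~\ref{sec:EM} constructs finite models of Eilenberg--MacLane spaces. We prove the upper bound in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. The appendix contains the proofs of three technical lemmas.

\section{Definitions}\label{sec:def}

\subsection{Admissible numbers and tame complexes}

Fix $Y$. We may assume that $m$ is large. A number is \emph{small} if its absolute value is at most $C^m$, and \emph{admissible} if it is at most $\exp(C^m)$. Here $C$ is independent of $m$, and the same $C$ is understood for all members of a family. A product of a small number of admissible factors is admissible.

A rational matrix is admissible if its dimensions, its entries and a common denominator are admissible. By Cramer's rule, the inverse of an invertible admissible matrix of \emph{small} size is admissible.

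A property holds \emph{in low degrees} if, for each fixed $k$, it holds in degrees at most $m+k$, with constants that may depend on $k$. All conditions on the size of chain complexes and their maps refer to low degrees. Chain complexes come with bases, and $\|\cdot\|$ denotes the $\ell^1$ norm.

A \emph{reduction} of a chain complex $C_*$ onto $D_*$ consists of chain maps $f:C_*\to D_*$ and $g:D_*\to C_*$ and a homotopy $h$ with $fg=1$ and $1-gf=\partial h+h\partial$. It is admissible if $f$, $g$, $h$ and both differentials are admissible.

\begin{definition}
A rational chain complex is \emph{tame} if it has an admissible reduction onto a complex of small dimension with zero differential. A simplicial set, or a pair, is tame if its rational chain complex is tame.
\end{definition}

The Eilenberg--Zilber and normalization equivalences are given by universal integer formulas with $2^{m^{O(1)}}$ terms in low degrees. We may therefore use them freely.

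\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(a)] Suppose that $C_*\to D_*\to C_*$ are admissible chain maps between admissible rational complexes, and that their composite is admissibly homotopic to the identity. If $D_*$ is tame or has small dimension, then $C_*$ is tame.
\item[(b)] Suppose that an admissible complex, over $\ZZ$ or $\QQ$, has a filtration of length $O(m)$ by subcomplexes spanned by basis elements. If the graded pieces have admissible reductions onto complexes $D^i_*$, then the whole complex has an admissible reduction onto $\bigoplus_iD^i_*$, with the differential changed by terms that strictly lower the filtration. In particular, if the graded pieces are tame then so is the complex.
\item[(c)] Suppose that $C_*$ is an integral complex and $C_*\otimes\QQ$ is tame. Then there is an admissible positive integer $A$ such that, in low degrees, $A$ kills the torsion of $H_*(C_*)$, and every integral boundary $z$ equals $\partial y$ for an integral chain with $\|y\|\le A\|z\|$.
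\end{enumerate}
\end{lemma}

\subsection{Simplicial groups}

For a simplicial group $F$, let $N_qF=\bigcap_{i\ge1}\ker(d_i:F_q\to F_{q-1})$. A \emph{cycle} is an element whose faces are all trivial. We say that a cycle $c\in F_q$ \emph{bounds} $y$ if $y\in N_{q+1}F$ and $d_0y=c$.

Given $y\in F_q$, apply the operations $y\mapsto y\,(s_{i-1}d_iy)^{-1}$ for $i=q,q-1,\dots,1$. The result is its \emph{normalization}
\[
\hat y=y\,u_y\in N_qF,
\]
where $u_y$ is a word of length less than $2^q$ in degeneracies of proper faces of $y$.

If $S$ is a simplicial set with one vertex, then $F[S]$ denotes Milnor's simplicial group \cite{MilnorFK}. In degree $q$ it is free on the $q$-simplices other than the basepoint. Thus $F[S]_0=1$, and simplicial operators do not increase the word length $|\cdot|$.

\section{From Chain Contractions to Lipschitz Maps}\label{sec:words}

In this section $F=F[S]$.

\subsection{Extending maps to a free simplicial group}

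\begin{lemma}\label{lem:central}
Let $j\ge1$, let $c\in F_j$ be a cycle and let $g\in F_j$. Then $[g,c]$ bounds an element of length at most $j2^{j+2}(|g|+|c|)$.
\end{lemma}
\begin{proof}
Put $g_0=g$ and $g_{i+1}=s_id_{i+1}g_i$. Then $g_j$ is a degeneracy of a vertex, so $g_j=1$. For $0\le i<j$, the element $y_i=[s_ig_i,s_{i+1}c]$ has faces
\[
d_{i+1}y_i=[g_i,c],\qquad d_{i+2}y_i=[g_{i+1},c],
\]
and its other faces are trivial. Hence $d_0\hat y_i=([g_i,c][g_{i+1},c]^{-1})^{\pm1}$. The product of the $\hat y_i^{\pm1}$ is the required element.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $(X,Z)$ be a pair of simplicial sets. Suppose that its normalized integral chain complex has maps $h:C_j\to C_{j+1}$, for $j\le m$, of $\ell^1$ operator norm at most $A\ge1$, with $\partial h+h\partial=1$ in these degrees. Then every simplicial map $\varphi:Z\to F$ with values of length at most $1$ extends to $Z\cup X^{(m)}$ with values of length at most $(2^mA)^{O(m)}$.
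\end{proposition}
\begin{proof}
Write $X^j=Z\cup X^{(j)}$. Extend $\varphi$ to $X^1$ by sending all new vertices and edges to $1$. Suppose that $\varphi$ is defined on $X^j$, where $1\le j<m$, with values of length at most $\ell$. Call an element \emph{controlled} if its length is at most $(2^mA)^{O(1)}\ell$. We will change $\varphi$ on the $j$-simplices outside $Z$, and then extend it to $X^{j+1}$ with controlled values.

For $j$-cycles write $c\approx c'$ if $c(c')^{-1}$ bounds a controlled element. Consider a product of $(2^mA)^{O(1)}$ conjugates of controlled cycles by controlled elements. By Lemma~\ref{lem:central}, up to $\approx$ we may delete the conjugating elements and reorder the factors. We use this below without comment.

Form normalizations in the free simplicial group on $X$, and extend $\varphi$ multiplicatively to words in simplices of $X^j$. Let $z$ be a nondegenerate $(j+1)$-simplex outside $Z$. Then $d_0\hat z$ is such a word, and we define the obstruction cycle
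\[
c(z)=\varphi(d_0\hat z).
\]
If $c(z)$ bounds $y$, then $\varphi$ extends over $z$ by $\varphi(z)=y\,\varphi(u_z)^{-1}$. For an integral chain $\kappa$, let $c(\kappa)$ be the corresponding product of the $c(z)^{\pm1}$, in any order. Note that the exponent sums in $d_0\hat z$ of the nondegenerate simplices outside $Z$ are the coefficients of $\partial z$.

First we show that
\begin{equation}\label{eq:cocycle}
c(\partial x)\approx1
\end{equation}
for each nondegenerate $(j+2)$-simplex $x$ outside $Z$. In the word $d_0\hat x$, substitute $z=\hat zu_z^{-1}$ for each letter outside $X^j$. This gives
\[
d_0\hat x=v\prod_i g_i\hat z_i^{\,\epsilon_i}g_i^{-1},\qquad\sum_i\epsilon_iz_i=\partial x,
\]
where $v$ and the $g_i$ are words of length $2^{O(m)}$ in simplices of $X^j$. The left side and all the conjugates lie in $N_{j+1}$, so $v$ does too. Apply $d_0$ and then $\varphi$. The left side becomes $1$, while the right side becomes $d_0\varphi(v)$ times a product of conjugates of the $c(z_i)^{\epsilon_i}$. This proves \eqref{eq:cocycle}.

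Now put $\varphi'(w)=\varphi(w)\,c(hw)^{-1}$ for each nondegenerate $j$-simplex $w$ outside $Z$. The new factor is a cycle, so this defines a simplicial map on $X^j$ with controlled values. Its obstruction cycles satisfy
\[
\varphi'(d_0\hat z)\approx c(z)\,c(h\partial z)^{-1}\approx c(\partial hz)\approx1.
\]
Thus $\varphi'$ extends to $X^{j+1}$ with controlled values. There are fewer than $m$ such steps.
\end{proof}

\subsection{Realizing words by spheres}

\begin{proposition}\label{prop:realize}
Let $\theta:\Sigma|S|\to Y$ be $\lambda$-Lipschitz on $\sigma\times[0,1]$ for each simplex $\sigma$ of dimension less than $m$. Let $w\in F_{m-1}$ be a cycle of length at most $\ell\ge1$. Then the image of $[w]$ under
\[
\pi_{m-1}(F)\cong\pi_m(\Sigma|S|)\xrightarrow{\theta_*}\pi_m(Y)
\]
has a representative with Lipschitz constant at most $\lambda(m\ell)^{O(m)}$.
\end{proposition}
\begin{proof}
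Let $\Gamma_q$ be the Cayley tree of $F_q$. Simplicial operators induce $1$-Lipschitz maps between these trees. The realization $|\Gamma_\bullet|$ is a contractible principal $|F|$-bundle over $\Sigma|S|$, and its connecting map is the isomorphism in the statement. Under it, the inclusion $S\to F$ induces the suspension homomorphism, up to sign.

For each face $\tau$ of $\Delta=\Delta^{m-1}$, take the product of $\tau$ with the ball of radius $\ell$ about $1$ in $\Gamma_{\dim\tau}$. Glue these products along the face operators, and give the resulting space $E$ its path metric. It maps to $|\Gamma_\bullet|$, and the composite map to $Y$ is $\lambda$-Lipschitz. The two sections $\Delta\times\{1\}$ and $\Delta\times\{w\}$ agree over $\partial\Delta$.

We deformation retract $E$ onto $\Delta\times\{1\}$, treating the faces $\tau$ in order of decreasing dimension. Consider the radial deformation retraction of $\tau\times[0,1]$ onto $\tau\times\{0\}\cup\partial\tau\times[0,1]$ from the point $(\text{barycenter},2)$. It never increases the second coordinate. Given $(t,y)\in E$ over $\tau$, apply it to $(t,\operatorname{dist}(1,y)/\ell)$, and move $y$ accordingly along its geodesic to $1$. In a tree this is $(m\ell)^{O(1)}$-Lipschitz. The whole deformation is therefore $(m\ell)^{O(m)}$-Lipschitz.

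Restrict the deformation to the section $w$. In $|\Gamma_\bullet|$ we obtain a based nullhomotopy of $w$. Its projection is a map $\Delta\times[0,1]\to Y$ that is constant on the boundary and represents the required class, up to sign. Passing to the round sphere costs a factor $m^{O(1)}$.
\end{proof}

\section{Finite Models of Eilenberg--MacLane Spaces}\label{sec:EM}

Put $M=m+5$, and let $b_n\le C^n$ be nonnegative integers for $2\le n\le M$. Using normalized cochains on the standard simplex, define
\[
P_q=\bigoplus_nC^{n-1}(\Delta^q;\ZZ^{b_n}),\qquad V_q=\ker(\delta|_{P_q}),\qquad W_q=\delta P_q=P_q/V_q.
\]
Then $P$ is contractible, and $W$ is the standard simplicial model of $\prod_nK(\ZZ^{b_n},n)$. We give cochains the supremum norm $|\cdot|$, which no simplicial operator increases.

\begin{proposition}\label{prop:EM}
For each admissible $r\ge1$ there are weak equivalences $W(r)\subset W'\supset W$ such that $W(r)$ is tame and contains every simplex of $W$ of norm at most $r$.
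\end{proposition}

Consider the convex set $U_q=\{\beta\in P_q\otimes\RR:|\delta\beta|\le r\}$. Let $\cN_q$ be the simplicial set whose $p$-simplices are the tuples $(x_0,\dots,x_p)$ in $P_q$ for which some $\beta\in U_q$ satisfies $|x_i-\beta|<1$ for all $i$. We call such a $\beta$ a \emph{witness}. Thus $\cN_q$ is the nerve of a cover of $U_q$ by relatively open convex sets, and it is contractible. The lattice $V_q$ acts freely on it. We need contractibility in a quantitative form.

\begin{lemma}\label{lem:nerve}
In low degrees, every reduced integral cycle $z$ of $\cN_q$ whose vertices have norm at most $\rho$ bounds a chain of $\ell^1$ norm at most $(2+\rho)^{m^{O(1)}}\|z\|$ whose vertices have norm at most $\rho+2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:EM}]
Simplicial operators in $q$ take witnesses to witnesses. Let $W(r)$ be the diagonal of the bisimplicial set $q\mapsto\cN_q/V_q$. Define $W'$ in the same way, but allowing all tuples. The inclusion $W(r)\subset W'$ is a weak equivalence because it is one for each fixed $q$. The constant tuples form a copy of $W$. Both $W$ and $W'$ are quotients of contractible simplicial sets by free actions of $V$, so $W\subset W'$ is a weak equivalence. If $|\delta x|\le r$, then $x$ is a witness for $(x,\dots,x)$. It remains to prove tameness.

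Let $q$ be a low degree, so that $P_q$ has small rank. The values on faces containing the vertex $0$ are integral coordinates on $V_q$, and the corresponding basis vectors have norm $1$. Subtracting a cocycle to make these values vanish moves any $x\in P_q$ to a vector of norm at most $|\delta x|$. For a vertex of $\cN_q$ this is at most $r+M+1$. The vertices of a simplex differ by at most $1$ in each coordinate. Hence $\cN_q/V_q$ has admissibly many simplices in low degrees.

The chains of $\cN_q$ and the cubical chains of $V_q\otimes\RR$ are free $\ZZ[V_q]$-resolutions of $\ZZ$. In the latter, a reduced cycle $z$ in a coordinate box of radius $\rho$ bounds a chain in that box of norm at most $\rho\operatorname{rank}(V_q)\|z\|$, by contracting one coordinate at a time. Construct equivariant comparison maps and homotopies between the two resolutions by induction on degree, using these fillings and Lemma~\ref{lem:nerve} on orbit representatives. Each of the $O(m)$ steps multiplies radii and norms by admissible factors. Passing to quotients gives an admissible reduction of $C_*(\cN_q/V_q)$ onto its homology $\bigwedge^*V_q$.

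By the Eilenberg--Zilber theorem we may replace $C_*(W(r))$ by the total complex of $C_*(\cN_\bullet/V_\bullet)$. Filter it by $q$. Lemma~\ref{lem:linear}(b) reduces it to $\bigoplus_{q,e}\bigwedge^eV_q$. The part of the new differential that preserves $e$ is the alternating sum of the face maps, and the other parts increase $e$. Filtering by $e$, it suffices to show that each complex $\bigwedge^eV_\bullet\otimes\QQ$ is tame.

Antisymmetrization makes this complex an admissible retract of $V_\bullet^{\otimes e}\otimes\QQ$. By the Eilenberg--Zilber theorem, the latter is admissibly equivalent to
\[
\Big(\bigoplus_n\QQ^{b_n}[n-1]\Big)^{\otimes e}.
\]
Since $n\le2(n-1)$, this has dimension at most $2^dC^{2d}$ in degree $d$. Lemma~\ref{lem:linear}(a) finishes the proof.
\end{proof}

\section{The Upper Bound}\label{sec:upper}

\subsection{A model of the loop space}

There is a principal torus bundle over $Y$ whose total space is simply connected and has finite $\pi_2$. Choose a finite $1$-reduced simplicial set $K$ of the homotopy type of this total space. Such a model can be built one cell at a time, since after finitely many horn fillings each attaching map is represented by a simplex.

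We use the geometric cobar construction of Adams and Baues \cite{Adams,Baues}; see \cite{Franz} for its triangulation. It is a simplicial monoid with one vertex, obtained by freely attaching a cube $(\Delta^1)^{d-1}$ for each nondegenerate $d$-simplex of $K$ with $d\ge2$. Its realization has a multiplicative weak equivalence to the Moore loop space of $|K|$. Its cubical cells are words in finitely many generating cubes of positive dimension, so there are at most $C^d$ of dimension $d$.

Compose this equivalence with the map to the loops of $Y$. By relative approximation, one generating cube at a time, we may assume that the loops and their durations are Lipschitz on each generating cube. Let $S$ be the cubical $(M+2)$-skeleton. A cell of $S$ involves at most $M+2$ generators. So the adjoint map
\[
\theta:\Sigma|S|\to Y
\]
satisfies the hypothesis of Proposition~\ref{prop:realize} with $\lambda=m^{O(1)}$.

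Let $Z$ be the universal cover of $S$. Its number of sheets is finite and independent of $m$, and $\pi_j(Z)\cong\pi_{j+1}(Y)$ for $2\le j\le M+1$. Filter $C_*(Z)$ by cubical skeleta. Each graded piece is a sum of relative chain complexes of cubes. The Eilenberg--Zilber theorem and Lemma~\ref{lem:linear}(b) thus give an admissible integral reduction onto the cellular complex. That complex has small dimension, so $Z$ is tame.

Since $Z$ is a skeleton of an $H$-space, Hopf's theorem shows that $H^*(Z;\QQ)$ is free graded-commutative through degree $M+1$. Let $b_n\le C^n$ be the number of generators in degree $n$. Tameness supplies a basis of each $H^n(Z;\QQ)$ consisting of admissible cocycles. Select algebra generators from these bases and clear denominators. In degree $2$, use instead a fixed cellular basis of $H^2(Z;\ZZ)$, transported by the integral reduction. These cocycles define a simplicial map
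\[
c:Z\to W
\]
with values of admissible norm. It is a rational homology isomorphism through degree $M$ and is surjective on $\pi_2$. Its homotopy fiber $\Phi$ is therefore simply connected.

\subsection{The homotopy groups of the fiber}

\begin{lemma}\label{lem:rank}
There is a constant $C=C(Y)$ such that $\pi_j(Y)$ can be generated by $C^j$ elements for every $j$.
\end{lemma}

\begin{proposition}\label{prop:order}
For $j\le m+1$, the group $\pi_j(\Phi)$ is finite and of admissible order.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:rank} and the long exact sequence, $\pi_j(\Phi)$ has a small number of generators. It suffices to find an admissible positive integer that kills it.

The map $c$ takes values in $W(r)$ for some admissible $r$. The mapping cone of $C_*(Z;\QQ)\to C_*(W(r);\QQ)$ is tame by Lemma~\ref{lem:linear}(b). By part (c), an admissible integer $A$ kills $H_i(W,Z;\ZZ)$ for $i\le M$. Consider the relative Serre spectral sequence
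\[
H_p(W;\tilde H_q(\Phi))\Longrightarrow H_{p+q+1}(W,Z).
\]
The group $\tilde H_q(\Phi)$ in column $0$ receives differentials only from lower rows, and its surviving quotient is killed by $A$. By induction, $A^{2^q}$ kills $\tilde H_q(\Phi)$ for $q<M$. Thus the admissible integer $a=A^{2^M}$ kills all these groups.

We now use Curtis's connectivity theorem \cite{Curtis}: if $G$ is a connected free simplicial group, then the term $\gamma_sG$ of its lower central series is $\lceil\log_2s\rceil$-connected. Take $G$ to be the Kan loop group of $\Phi$. Then $\pi_j(\Phi)=\pi_{j-1}(G)$ has a filtration whose quotients are subquotients of
\[
\pi_{j-1}(\operatorname{Lie}^s(G^{\mathrm{ab}})),\qquad1\le s\le2^j,
\]
where $\operatorname{Lie}^s$ is the degree $s$ part of the free Lie ring.

Under the Dold--Kan correspondence, $G^{\mathrm{ab}}$ is homotopy equivalent to a sum of two-term free resolutions of the groups $H_{i+1}(\Phi)$, placed in degrees $i$ and $i+1$. Discard the summands with $i>j$; this changes nothing in simplicial degrees at most $j$. On the remaining sum, multiplication by $a$ is nullhomotopic. The functor $\operatorname{Lie}^s$ preserves simplicial homotopies and takes multiplication by $a$ to multiplication by $a^s$. Hence the $s$-th quotient is killed by $a^s$, and $\pi_j(\Phi)$ is killed by $a^{4^j}$.
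\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

Consider $c_*:\pi_{m-1}(Z)\to\ZZ^{b_{m-1}}$. By Proposition~\ref{prop:order}, its kernel and cokernel have admissible order. The kernel is the torsion subgroup, which proves the last assertion of the theorem.

Choose an admissible $r$ that bounds both the values of $c$ and the order of the cokernel. A subgroup of $\ZZ^{b}$ of index at most $r$ is generated by its vectors of norm at most $r$. So the set
\[
\mathcal G=\{\alpha\in\pi_{m-1}(Z):|c_*\alpha|\le r\}
\]
generates $\pi_{m-1}(Z)\cong\pi_m(Y)$ and contains all torsion classes. We show that its elements have representatives with admissible Lipschitz constants.

\medskip\noindent\emph{Step 1: the tower.}
The map $c:Z\to W(r)$ has homotopy fiber $\Phi$. Form its Moore--Postnikov tower
\[
Z\to X=X_{m+1}\to X_m\to\dots\to X_1=W(r).
\]
Here $X_j\to X_{j-1}$ is pulled back from the standard simplicial path fibration along a cocycle representing the $k$-invariant. It is a principal bundle whose group $E$ is the standard model of $K(\pi_j(\Phi),j)$. The group $E_q$ has $|\pi_j(\Phi)|^{\binom qj}$ elements, so $X$ has admissibly many simplices in low degrees. The map $Z\to X$ is $(m+2)$-connected.

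Let $\alpha\in\mathcal G$. Then $c_*\alpha$ is represented by a single simplex of $W$ with trivial faces and norm at most $r$. This simplex lies in $W(r)$. Since $X\to W(r)$ is a Kan fibration, it lifts to an $(m-1)$-simplex $\xi_\alpha$ of $X$ that has all faces at the basepoint and represents $\alpha$.

\medskip\noindent\emph{Step 2: $X$ is tame.}
We reduce the unnormalized complex $C_*(X_j;\QQ)$ onto $C_*(X_{j-1};\QQ)$. Let $f$ be the projection, and let $g$ send each simplex to the average of its lifts. The face maps of $E$ are surjective homomorphisms, so $g$ is a chain map. Clearly $fg=1$.

Let $\Pi_q$ be the group of maps $\Delta^q\times\Delta^1\to E$ that vanish on $\Delta^q\times\{0\}$. Its order is at most $|E_{q+1}|^{q+1}$. For a $q$-simplex $x$ and $\gamma\in\Pi_q$, the action gives a prism $\gamma\cdot x$ in $X_j$ starting at $x$. Average its chain over $\gamma$. The face maps $\Pi_q\to\Pi_{q-1}$ and the endpoint map $\Pi_q\to E_q$ are surjective homomorphisms, so they preserve uniform measures. The average is therefore a chain homotopy from $1$ to $gf$.

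These $m$ reductions are admissible, and so is their composite. Since $W(r)$ is tame, so is $X$.

\medskip\noindent\emph{Step 3: short words.}
Replace $X$ by the mapping cylinder of $Z\to X$. The pair $(X,Z)$ is tame by Lemma~\ref{lem:linear}, and its integral homology vanishes through degree $m+2$. For a basis element $x$ of its normalized chain complex, define $hx$ inductively as an integral filling of $x-h\partial x$ given by Lemma~\ref{lem:linear}(c). The norm of $h$ grows by an admissible factor in each degree. It is thus admissible through degree $m$.

Proposition~\ref{prop:extend} extends the map $Z\to S\to F[S]$ to a map $\varphi$ on $Z\cup X^{(m)}$ whose values have admissible length. In this subcomplex $\xi_\alpha$ is freely homotopic to $\alpha$. Hence $\varphi(\xi_\alpha)$ is a cycle that represents the image of $\alpha$ in $\pi_{m-1}(F[S])$. Proposition~\ref{prop:realize} now gives a map $S^m\to Y$ in the class $\alpha$ with admissible Lipschitz constant. \qed

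\section{The Lower Bounds}\label{sec:lower}

\subsection{The complex and its machine}

Let $B_1$ be a wedge of three $3$-spheres $a_0,a_1,a_*$. Let $B_2$ be a wedge of two $3$-spheres $b,b_*$, and put $B=B_1\times B_2$. Then
\[
\Lambda=H_*(\Omega B;\ZZ)=\ZZ\langle a_0,a_1,a_*\rangle\otimes\ZZ\langle b,b_*\rangle,
\]
with all letters in degree $2$. A basis consists of the products $uv$, where $u$ is a word in the first alphabet and $v$ is a word in the second.

Wedge two more $3$-spheres $D$ and $U$ onto $B$. Attach six $6$-cells $e_0,\dots,e_5$ along the following combinations of Whitehead products:
\begin{equation}\label{eq:moves}
\begin{aligned}
e_0&:\ -[a_*,D], & e_1&:\ [b,D]-2[a_0,D], & e_2&:\ [a_0,U]-[a_1,D],\\
e_3&:\ [a_1,U]-[b,U],\quad & e_4&:\ [b_*,D]-[b_*,U],\quad & e_5&:\ [a_*,U].
\end{aligned}
\end{equation}
This is the complex of Theorem~\ref{thm:lower}, and we call it $Y$. Reading $[x,D]$ as $xD$ and $[x,U]$ as $xU$ in \eqref{eq:moves} defines a map of free left $\Lambda$-modules
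\[
\partial:\Lambda\{e_0,\dots,e_5\}\to\Lambda\{D,U\}.
\]

\begin{lemma}\label{lem:machine}
Let $k\ge0$. In every element of $\ker\partial$, the coefficient of $b_*b^ke_5$ is $2^{2^k-1}$ times the coefficient of $b_*b^ke_0$. For some homogeneous element these coefficients are nonzero.
\end{lemma}
\begin{proof}
Call $uvD$ and $uvU$ \emph{configurations} if $u$ and $v$ are both nonempty. By \eqref{eq:moves}, each configuration occurs in the boundaries of exactly two basis elements. One is determined by the last letter of $u$ and the other by the last letter of $v$. It occurs with coefficient $1$ in one of them, the \emph{outgoing move}, and with a negative coefficient in the other, the \emph{incoming move}. In an element of $\ker\partial$ these two moves have equal coefficients, unless the incoming move is of type $e_1$. In that case the coefficient doubles.

We claim that the outgoing moves lead from $u\,b_*b^hD$ to $u\,b_*b^hU$, using type $e_1$ exactly $2^h-1$ times. For $h=0$ this is a single move of type $e_4$. For $h>0$, put $v=b_*b^{h-1}$. By induction the sequence is
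\[
u\,vb\,D\xrightarrow{e_1}ua_0\,v\,D\to\cdots\to ua_0\,v\,U\xrightarrow{e_2}ua_1\,v\,D\to\cdots\to ua_1\,v\,U\xrightarrow{e_3}u\,vb\,U,
\]
and it uses type $e_1$ exactly $1+2(2^{h-1}-1)$ times.

The incoming move of $a_*b_*b^kD$ is $b_*b^ke_0$, and the outgoing move of $a_*b_*b^kU$ is $b_*b^ke_5$. This proves the first assertion. Each of these two moves has only one term in its boundary. So the sum of all moves along the path, with the prescribed coefficients, lies in $\ker\partial$.
\end{proof}

\subsection{The coefficients as integrals}

Put $m=2k+8$ and $\bar Y=B\vee S^6_0\vee\dots\vee S^6_5$. Choose a map $\kappa:Y\to\bar Y$ that is the identity on $B$, collapses $D$ and $U$, and takes the homology class of $e_r$ to that of $S^6_r$. The ring $H_*(\Omega\bar Y;\ZZ)$ is the free product of $\Lambda$ with a tensor algebra on classes $s_0,\dots,s_5$ of degree $5$. For $\alpha\in\pi_m(Y)$, let $I_{u,v,r}(\alpha)\in\ZZ$ be the coefficient of the monomial $uvs_r$ in the Hurewicz image of $\kappa_*\alpha$ in $H_{m-1}(\Omega\bar Y)$. Here $u$ and $v$ have $k+1$ letters in total.

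\begin{lemma}\label{lem:cycles}
The elements $\sum I_{u,v,r}(\alpha)\,uve_r$, for $\alpha\in\pi_m(Y)$, lie in $\ker\partial$ and span its part with $k+1$ letters over $\QQ$.
\end{lemma}
\begin{proof}
The cellular Lie model of $Y$ \cite[\S24]{FHT} is free on generators of degree $2$ for the $3$-cells and of degree $5$ for the $6$-cells. Its differential is given by the attaching maps, and its homology is $\pi_*(\Omega Y)\otimes\QQ$. Give $D$, $U$ and the $e_r$ weight one, and give the other generators weight zero. The differential preserves weight.

The weight one part is the free module on $D,U,e_0,\dots,e_5$ over the enveloping algebra of the Lie model of $B$, acting by brackets. That algebra maps quasi-isomorphically to $\Lambda\otimes\QQ$. Hence the weight one homology in the odd degree $m-1$ is the corresponding part of $\ker\partial\otimes\QQ$.

There are no brackets in degrees $2$ and $5$, so a Lie model of $\kappa$ is determined by its effect on homology. It kills $D$ and $U$ and sends $e_r$ to $s_r$. Thus only weight one contributes to $I_{u,v,r}$. The Hurewicz map takes brackets to commutators. It therefore takes $\operatorname{ad}_u\operatorname{ad}_v(s_r)$ to $uvs_r$ plus monomials that do not end in $s_r$. So, up to an overall sign, the sum in the statement is the weight one component of $\alpha$.
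\end{proof}

\begin{lemma}\label{lem:integral}
There is a constant $C$, independent of $m$, such that $|I_{u,v,r}(\alpha)|\le\big(Cm(1+\Lip(\alpha))\big)^{2m}$.
\end{lemma}
\begin{proof}
We express the coefficient as one of Chen's iterated integrals \cite{Chen}. For each letter $x$, choose a smooth $3$-form of integral one on the corresponding sphere, supported away from the basepoint. Let $\omega_x$ be its pullback to $\bar Y$. Define $6$-forms $\omega_r$ from the spheres $S_r^6$ in the same way. Write $u=u_1\cdots u_i$ and $v=v_1\cdots v_j$, and consider the polytope
\[
Q=\{0\le t_1\le\dots\le t_i\le t,\quad0\le t'_1\le\dots\le t'_j\le t,\quad t\le1\}.
\]
Given a Lipschitz family of based loops in $\bar Y$, integrate the form
\[
\omega_{u_1}(t_1)\wedge\dots\wedge\omega_{u_i}(t_i)\wedge\omega_{v_1}(t_1')\wedge\dots\wedge\omega_{v_j}(t'_j)\wedge\omega_r(t)
\]
over the product of the parameter space with $Q$. Here $\omega(t)$ is the pullback of $\omega$ by evaluation at time $t$.

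The form is closed and vanishes on each facet of $Q$. Indeed, on a facet either a factor is evaluated at the basepoint, or two factors with zero product on $\bar Y$ are evaluated at the same time. By Stokes's theorem the integral depends only on the homology class of the family.

A monomial is represented by concatenating families of loops, each of which sweeps out one sphere. On this representative the integral is nonzero only if each segment contains exactly one of the times, and that time carries the matching form. So the integral is $\pm1$ on $uvs_r$ and zero on all other monomials. It therefore computes $\pm I_{u,v,r}$.

We may take $\kappa$ to be Lipschitz. Then $\kappa_*\alpha$ is represented by a family of based loops $S^{m-1}\times[0,1]\to\bar Y$ with Lipschitz constant at most $C(1+\Lip(\alpha))$. The integrand has degree $3k+9\le2m$. It is the pullback of a form of norm at most $C^m$ by a map of Lipschitz constant at most $Cm(1+\Lip(\alpha))$. The volume of $S^{m-1}\times Q$ is bounded independently of $m$.
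\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:machine} and~\ref{lem:cycles}, the homomorphism $I_{1,\,b_*b^k,\,0}:\pi_m(Y)\to\ZZ$ is nonzero. Every generating set contains a class $\alpha$ on which it is nonzero. For this class,
\[
2^{2^k-1}\le|I_{1,\,b_*b^k,\,5}(\alpha)|\le\big(Cm(1+\Lip(\alpha))\big)^{2m}.
\]
As $k=m/2-4$, we obtain $\Lip(\alpha)\ge\exp(2^{m/3})$ for large $m$.

For the manifold, take the double of a smooth regular neighborhood of $Y$ in a Euclidean space of high dimension. It is simply connected and retracts onto $Y$. A Lipschitz map homotopic to the retraction is surjective on all homotopy groups, so the same estimate applies with a larger $C$.
\end{proof}

\subsection{The three-sphere}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Suppose that $f:S^{2p}\to S^3$ has Lipschitz constant less than $p-1$. The images of the meridians form a family of paths of length less than $(p-1)\pi$. After appending a short segment we may assume that their common endpoints are neither equal nor antipodal. For each $i\ge0$ there is one geodesic between these endpoints with length in $(i\pi,(i+1)\pi)$, and it has index $2i$.

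By Morse theory \cite{MilnorMorse}, the adjoint $S^{2p-1}\to\Omega S^3$ factors up to homotopy through the $(2p-4)$-skeleton of $\Omega S^3$. The cohomology of $\Omega S^3$ is a divided power algebra, so this skeleton is $p$-locally equivalent to $\mathbb{CP}^{p-2}$. But $\pi_{2p-1}(\mathbb{CP}^{p-2})=\pi_{2p-1}(S^{2p-3})=\ZZ/2$. Hence $f$ does not have order $p$. On the other hand, $\pi_{2p}(S^3)$ contains an element of order $p$ \cite{Serre}.
\end{proof}

\appendix
\section{Technical Lemmas}

\subsection{Linear algebra}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
(a) We may assume that $D_*$ has small dimension. Inverting a maximal nonsingular minor in each degree gives an admissible $s_D$ with $\partial s_D\partial=\partial$. Write $1-gf=\partial h+h\partial$ for the given maps. Then $s=h+gs_Df$ satisfies $\partial s\partial=\partial$. Put $s'=(1-\partial s)s$. The map
\[
\pi=1-\partial s'-s'\partial=(1-\partial s)(1-s\partial)
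\]
projects onto a complement of the boundaries in the cycles. Its rank is small, because $H_*(C_*)$ is a retract of $H_*(D_*)$. Choose a basis of its image among its columns, and invert a maximal nonsingular minor of these columns. This factors $\pi$ admissibly through $H_*(C_*)$ and gives the required reduction.

(b) This is the perturbation lemma \cite{Gugenheim}. Replacing $h$ by $(1-gf)h(1-gf)$ and then by $h\partial h$ arranges its side conditions $fh=hg=h^2=0$. Its formulas are products of the given maps with the series $\sum_i(-h\epsilon)^i$ or $\sum_i(-\epsilon h)^i$, where $\epsilon$ is the part of the differential that lowers the filtration. These series have $O(m)$ terms, so they are admissible. The last assertion follows from (a).

(c) Tameness gives an admissible $s$ with $\partial s\partial=\partial$. Let $a$ be an admissible common denominator of $s$. If an integral cycle $z$ is a rational boundary, then $az=\partial(asz)$. This proves the assertion about torsion.

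Now suppose that $z=\partial y$ with $y$ integral. Then $y-sz=(1-s\partial)y$ is a rational combination of the integral cycles $a(1-s\partial)e$, where $e$ runs over the basis. Subtract from $y$ the combination given by the integer parts of the coefficients. The result is an integral filling of $z$ at admissible distance from $sz$. Since $\|z\|\ge1$ unless $z=0$, the bound follows.
\end{proof}

\subsection{Fillings in the nerve}

\begin{proof}[Proof of Lemma~\ref{lem:nerve}]
Choose a witness $\beta(\tau)$ for each finite vertex set $\tau$ that has one. Map the barycentric subdivision of each simplex of $z$ affinely to $U_q$, sending the barycenter of a face to the witness of its vertex set. Cone the resulting cycle to $0$. Subdivide barycentrically $O(m\log(2+\rho))$ more times, until all diameters are less than $1/2$. The resulting chain has norm at most $(2+\rho)^{m^{O(1)}}\|z\|$.

Replace each vertex $v$ by a nearest lattice point $R(v)$. Any point of a subdivided simplex is a witness for its rounded vertices. So we obtain a chain in $\cN_q$ whose boundary is the rounded subdivision of $z$.

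It remains to compare this cycle with $z$. Let $v$ be a vertex of the fine subdivision of a simplex of $z$. It lies in a unique open simplex of the first barycentric subdivision, which corresponds to a flag of faces. Let $\tau(v)$ be the smallest face in that flag, and let $R'(v)$ be the first vertex of $\tau(v)$.

For the vertices $v_i$ of a fine simplex, the faces $\tau(v_i)$ are nested. Choose the $v_i$ with the largest such face. Its image in $U_q$ is a convex combination of witnesses for faces containing all the $\tau(v_j)$. It is therefore a common witness for all the $R'(v_j)$ and all the $R(v_j)$. Thus the usual prism operator gives a homology in $\cN_q$ between the cycles defined by $R$ and $R'$.

Finally, subdivision followed by $R'$ sends each simplex to a chain on that simplex's own vertices. Coning off within these vertex sets, by induction on degree, gives a chain homotopy to the identity. Both homotopies satisfy the stated bounds.
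\end{proof}

\subsection{The number of generators}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Write $\ll$ for coefficientwise inequality of power series. Define $u_1=t/(1-t)$ and $u_{n+1}=tu_n/(1-tu_n)$. By the bar spectral sequence, for every cyclic group $\pi$ the reduced Poincar\'e series of $K(\pi,n)$ over any field is $\ll u_n$. At $t=1/4$, the identity
\[
t^{n+1}/u_{n+1}=t^n/u_n-t^{n+1}
\]
gives $t^n/u_n\ge2/3$. Hence $u_n\ll2t^n/(1-4t)$.

Let $r_j$ be the least number of generators of $\pi_j(Y)$, and put $R_j=\sum_{3\le i\le j}r_it^{i-1}$. Let $P$ be the polynomial counting the cells of $Y$, multiplied by $(1-t)^{-r_2}$. By the Hurewicz theorem, $r_j$ is the largest $j$-th mod $p$ Betti number of the $(j-1)$-connected cover of $Y$, as $p$ varies. The Serre spectral sequences of the Whitehead tower show that, for $j\ge3$, $r_j$ is at most the coefficient of $t^j$ in
\[
P\exp\big(2R_{j-1}/(1-4t)\big).
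\]

Separate the constant, linear and higher terms of the exponential. In the linear term, $r_it^{i-1}$ with $i<j$ must be multiplied by at least $t^2$ to contribute to $t^j$. Multiplying these inequalities by $t^j$ and summing gives
\[
tR_j(t)\le C\big(t^3+t^2R_{j-1}(t)+R_{j-1}(t)^2\big)
\]
whenever $0<t\le1/8$ and $R_{j-1}(t)\le1$. Here $C$ depends only on $Y$.

Fix $t$ so small that $3Ct^2\le t^{3/2}$. Starting from $R_2=0$, induction gives $R_j(t)\le t^{3/2}$ for all $j$. Thus $r_j\le t^{-j}$ for $j\ge3$.
\end{proof}

\end{document}
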